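# Loop Grassmannians of Surfaces and Langlands Duality

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

In this paper we extend the geometric Satake isomorphism to surfaces with boundary. Let $G$ be a connected complex reductive group, $\check G$ its dual group over $\mathbb Z$, and $\Sigma$ a compact oriented surface with marked points on its boundary. We show that the coordinate ring of the space of framed $\check G$-local systems on $\Sigma$, twisted by a central sign, is canonically a ring of algebraic cycles on the space of $G(\mathbb C((t)))$-local systems on $\Sigma$ (Theorem 5.5). This ring therefore has a $\mathbb Z$-basis which is permuted by the mapping class group and has non-negative structure constants. We also obtain a description, by perverse sheaves, of the tensor category of quasi-coherent sheaves on the stack of these $\check G$-local systems.

For a disc with one marked point the last statement is the equivalence of Ginzburg and Mirković–Vilonen [G, MV1, MV2]. Discs with two and three marked points exhibit $\check G$ itself, with its group law, as the spectrum of a ring of cycles. The bases of representations found in [MV1] appear in the associated graded of this ring. For a surface of genus $h$ with one hole, we find that the irreducible components of maximal dimension of
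$$\Big\{(a_i,b_i)\in G(\mathbb C((t)))^{2h}\ :\ \prod[a_i,b_i]\in G(\mathbb C[[t]])\Big\}$$
form a basis of the ring of invariants $\mathbb Z[\check G^{2h}]^{\check G}$.

The equivalence of [MV1] has been extended to general coefficients [MV2], derived categories [BF], ramified groups [ALRR] and motives [CHS]. The work closest to ours is that of Goncharov and Shen [GS1]. They introduced loop Grassmannians of surfaces and parametrized their top components by tropical points. They conjectured that this set indexes a canonical basis of functions, invariant under the mapping class group. They constructed such a basis for discs (see also [FKK, FK]); for other surfaces their bases depend on a triangulation. We construct a canonical basis from the top components for all these surfaces, over $\mathbb Z$, and we identify the multiplication. Invariant bases of a different origin come from cluster theory [GHKK, GS2], and we do not compare them with ours.

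Several ideas are borrowed. Multiplying cycles by specialization was proposed by Anderson [A] and carried out for the unipotent group in [BKK]; tensor products are treated in [BGL]. Ring objects made from dualizing complexes occur in [BFN]. Our ring object for the disc with two marked points is a form of the regular sheaf of [ABG], and is closely related to the representing objects of [MV2, §9]. Building local systems from ribbon graphs follows [FR], and the central twist is that of [FG].

We use the integral Satake equivalence as an input and do not reprove it. We do not obtain a basis for closed surfaces.

## 2. The Loop Grassmannian of a Surface

Put $L=G(\mathbb C((t)))$ and $L^+=G(\mathbb C[[t]])$, and let $L_n\subset L^+$ be the $n$-th congruence subgroup. Let $\mathcal G=L/L^+$ and $\mathcal H=L^+\backslash\mathcal G$. We call a reduction of an $L$-torsor to $L^+$ a *lattice*. Thus $\mathcal H$ classifies $L$-torsors with two lattices.

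Fix a maximal torus and a Borel subgroup $T\subset B$, let $\bar N$ be the opposite unipotent radical, and write $\operatorname{ht}\nu=\langle\rho,\nu\rangle$. For a dominant coweight $\lambda$ the orbit $\mathcal G_\lambda=L^+t^\lambda$ is simply connected of dimension $2\operatorname{ht}\lambda$. We set $\lambda^*=-w_0\lambda$. We write $T_\nu$ for the orbit $\bar N(\mathbb C((t)))t^\nu$ and $\bar T_\nu$ for its closure.

All complex ind-schemes carry the reduced structure. Sheaves are sheaves of abelian groups in the classical topology, and all functors are derived. A complex on $\mathcal H$ is an equivariant complex on $\mathcal G$, and its perversity is measured on $\mathcal G$. Let $\mathrm P$ be the category of equivariant perverse sheaves with finite dimensional support, $\delta$ its unit object, and $F=\mathbb H^*$. We call $\mathcal A\in \mathrm P$ *flat* if $F(\mathcal A)$ is torsion free.

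Let $X=\mathbb A^1$, with coordinate $x$, and let $U=X-\{0\}$. Completing the $t$-line along $t(t-x)=0$ in place of $t=0$, we get families $L_X$, $L_X^+$, $L_{X,n}$, $\mathcal G_X$ over $X$. The fiber of $\mathcal G_X$ at $0$ is $\mathcal G$, and its restriction to $U$ is $\mathcal G\times\mathcal G\times U$. The inclusion of the fiber at $0$ is always denoted by $i$. We use the following results of [MV2]; see also [BR].

**(2.1)**

a) The convolution map $L\times^{L^+}\mathcal G\to\mathcal G$ is stratified semi-small.

b) For $\mathcal A\in\mathrm P$ we have $H^k_{\bar T_\nu}(\mathcal G,\mathcal A)=0$ if $k<2\operatorname{ht}\nu$. The functors $F_\nu=H^{2\operatorname{ht}\nu}_{\bar T_\nu}(\mathcal G,-)$ are exact, and forgetting supports gives $\bigoplus F_\nu\cong F$.

c) If $\mathcal A,\mathcal B$ are flat, then $\mathcal A\boxtimes\mathcal B$ on $\mathcal G\times \mathcal G\times U$ has a unique extension $\mathcal A*_X\mathcal B$ to $\mathcal G_X$ which is locally acyclic over $X$ with perverse fibers. Its fiber at $0$ is $\mathcal A*\mathcal B$. The constancy of its direct image on $X$ defines the tensor structure of $F$. The analogous families with several moving points define the associativity and commutativity constraints. The closure of $\bar T_\nu\times\bar T_{\nu'}\times U$ meets the fiber at $0$ inside $\bar T_{\nu+\nu'}$.

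d) The functor $F$ identifies $\mathrm P$ with the tensor category of $\check G$-modules which are finitely generated over $\mathbb Z$. The $F_\nu$ become the weight spaces. For $j:\mathcal G_\lambda\hookrightarrow\mathcal G$, the sheaves ${}^pj_!\mathbb Z[2\operatorname{ht}\lambda]$ and ${}^pj_*\mathbb Z[2\operatorname{ht}\lambda]$ become the Weyl module and the dual Weyl module of highest weight $\lambda$.

As usual, the commutativity constraint is corrected by the parity of $2\operatorname{ht}$. All our functors preserve this parity. We apply (2.1) to the groups $G^M$, for $M$ a finite set, and then write $\mathrm P(M)$ for $\mathrm P$.

A *marked surface* is a compact oriented surface $\Sigma$ without closed components, together with a finite set $M\subset\partial\Sigma$ which meets every boundary circle. The components of $\partial\Sigma-M$ are its *intervals*. Discs with two and three marked points are called *bigons* and *triangles*.

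Let $\mathcal G_\Sigma$ be the space of $L$-local systems on $\Sigma$ trivialized along each interval. Equivalently, it is the space of homomorphisms to $L$ from the fundamental groupoid, taken with one base point in each interval. We compose paths from left to right. Let $\partial_m\in L$ be the holonomy along the boundary across $m\in M$, and put
$$p:\mathcal G_\Sigma\to\mathcal G^M,\qquad p=(\partial_mL^+)_{m\in M}.$$
The *gauge group* has one factor $L^+$ for each interval and acts by changing the trivializations. If we label each interval by the marked point which follows it, then $p$ is $(L^+)^M$-equivariant. The quotient stack $\mathcal X_\Sigma$ classifies local systems with a flat lattice on each interval, and $p$ descends to a map $\mathcal X_\Sigma\to\mathcal H^M$. This is the surface Grassmannian of [GS1], up to conventions.

For a disc with one marked point $\mathcal G_\Sigma$ is a point. In that case our statements are either trivial or contained in (2.1), so we ignore such components in the proofs.

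A *skeleton* is a graph $\Gamma\subset\Sigma$ with vertex set $M$ which is a deformation retract of $\Sigma$. It presents $\Sigma$ as a union of discs, one for each vertex, and ribbons, one for each edge. Let $E$ be the set of edges, and orient them. The holonomies $g_e$ across the ribbons identify $\mathcal G_\Sigma$ with $L^E$, and $\partial_m$ is the ordered product of the elements $g_e^{\pm1}$ over the half-edges at $m$.

Suppose that two distinct edges of $\Gamma$ are sides of a triangle whose interior misses $\Gamma$. Replacing one of them by the third side gives a new skeleton. We call this operation a *slide*.

**Lemma 2.2.** *Any two skeleta are related by isotopies and slides.*

A *cylinder* in $L^E$ is the preimage $Y$ of a closed subvariety $Y_n\subset (L/L_n)^E$ of finite type. We put
$$\dim Y=\dim Y_n-d_n,\qquad d_n=n\,|E|\dim G .$$
This number does not depend on $n$, and it may be negative. For example, $(L^+)^E$ has dimension $0$. We define the dimension of a closed subset of $L^E$ as the supremum of the dimensions of the cylinders in it. The same definitions apply to the family $\mathcal G_{\Sigma,X}$ obtained from $L_X$, with $2d_n$ in place of $d_n$.

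**Lemma 2.3.** *A cylinder $Y\subset\mathcal G_\Sigma$ for one skeleton is a cylinder for every other. Let $Y_n$ and $Y'_n$ be the two systems of truncations. For $n'\gg n\gg0$, the identity of $Y$ induces a smooth map $Y_{n'}\to Y'_n$ whose fibers are acyclic of dimension $d_{n'}-d_n$. The analogous statement holds over $X$.*

Both lemmas are proved in the appendix.

Let $Y$ be a gauge invariant cylinder. For large $n$ the map $p|Y$ factors through a map $p_n:Y_n\to\mathcal G^M$, and we set
$$\mathcal D_Y=p_*\omega_Y:=p_{n*}\,\omega_{Y_n}[-2d_n].\tag{2.4}$$
This is a bounded constructible complex on $\mathcal H^M$. By Lemma 2.3 it is independent of $n$ and of the skeleton. The identifications are transitive, since they are all induced by the identity of $Y$. In the same way dimensions, Borel–Moore homology (with degrees lowered by $2d_n$), and divisors of functions on cylinders are intrinsic.

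Inclusions of cylinders make the $\mathcal D_Y$ into an inductive system $\mathcal D_\Sigma$. Over $X$ we define $\mathcal D_{\Sigma,X}=p_*\omega[-2]$ in the same manner. Its restriction to $U$ is $\mathcal D_\Sigma\boxtimes\mathcal D_\Sigma$, and $i^!\mathcal D_{\Sigma,X}[2]=\mathcal D_\Sigma$ by base change.

## 3. The Convolution Functor

Let $\phi:M'\to M$ be a surjection of finite sets, with a linear order on each fiber. Let $\widetilde{\mathcal H}$ be the stack which classifies, for each $m\in M$, an $L$-torsor with a sequence of $|\phi^{-1}(m)|+1$ lattices. Taking the consecutive pairs of lattices, or the first and the last, gives maps
$$\mathcal H^{M'}\xleftarrow{\ q\ }\widetilde{\mathcal H}\xrightarrow{\ r\ }\mathcal H^M .\tag{3.1}$$
The fibers of $q$ are products of copies of $L^+$, and $r$ is a product of iterated convolution maps. We put $c=r_*q^*$.

We say that an object of $\mathrm P(M')$ *comes from the factor* $m'$ if it is the external product of some $\mathcal A\in \mathrm P$, in position $m'$, with copies of $\delta$. The functor $c$ takes it to the corresponding object coming from the factor $\phi(m')$.

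We recall one fact from Tannakian theory [Sa, Ch. II]. Let $H$ be a reductive group over $\mathbb Z$, and let $F$ be the forgetful functor on $H$-modules which are free of finite rank. If $F'$ is another faithful exact symmetric tensor functor to free $\mathbb Z$-modules, then $\operatorname{Isom}^\otimes(F,F')$ is an $H$-torsor, and $F'$ is the twist of $F$ by it.

**Lemma 3.2.** *The functor $c$ is t-exact and defines a tensor functor $\mathrm P(M')\to\mathrm P(M)$. There is a unique isomorphism of tensor functors $F\circ c\cong F$ which is the identity on objects coming from a single factor. It identifies $c$ with restriction along the diagonal map $\check G^M\to\check G^{M'}$, and it is compatible with composition of surjections.*

*Proof.* The t-exactness follows from (2.1a). In particular, $c$ preserves flat objects. Every object is a cokernel of a map of flat objects, so it suffices to consider these.

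The diagram (3.1) exists over $X$. The resulting functor commutes with restriction to fibers. It also preserves local acyclicity, being a smooth inverse image followed by a proper direct image. Hence it takes $\mathcal A*_X\mathcal B$ to $c\mathcal A*_Xc\mathcal B$. This gives the tensor structure. The same argument with two and three moving points shows that it respects the constraints.

Thus $F\circ c$ is an exact symmetric tensor functor. It preserves ranks, so it is faithful, and it defines a $\check G^{M'}$-torsor. A torsor under a product is the product of the induced torsors, and each of these is trivialized by the identity on the corresponding factor. This proves existence and uniqueness.

An element $g\in\check G^M$ acts on $F\circ c\cong F$ as an element of $\check G^{M'}$. Looking at the factor $m'$, we see that the component of this element is $g_{\phi(m')}$. Compatibility with composition follows from uniqueness. ∎

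Now let $\Sigma'$ be a surface with marked points $M'$. For each $m\in M$, attach a disc to $\Sigma'$ along small boundary arcs around the points $m'_1<\dots<m'_d$ of $\phi^{-1}(m)$. Give this disc one new marked point $m$, arranged so that
$$\partial_m=\partial_{m_1'}\cdots\partial_{m_d'}.$$
If the result $\Sigma$ has no unmarked boundary circle, we say that $\Sigma$ is *glued from* $\Sigma'$. For instance, a skeleton exhibits $\Sigma$ as glued from a disjoint union of bigons, namely the ribbons.

Each interval of $\Sigma$ is a chain of intervals of $\Sigma'$ and sides of the discs. Therefore restriction of local systems identifies $\mathcal G_\Sigma$ with $\mathcal G_{\Sigma'}$, and makes the gauge group of $\Sigma$ a subgroup of that of $\Sigma'$. This identification preserves dimensions, because a skeleton of $\Sigma'$ gives a skeleton of $\Sigma$ with the same coordinates $g_e$.

**Proposition 3.3.** *If $\Sigma$ is glued from $\Sigma'$, then $\mathcal D_\Sigma=c\,\mathcal D_{\Sigma'}$. This holds term by term for cylinders invariant under the gauge group of $\Sigma'$. It also holds over $X$, and it is transitive for successive gluings.*

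*Proof.* A point of $\mathcal X_\Sigma$ consists of a point of $\mathcal X_{\Sigma'}$, local systems with lattices on the attached discs, and identifications along the attaching arcs. Hence
$$\mathcal X_\Sigma=\mathcal X_{\Sigma'}\times_{\mathcal H^{M'}}\widetilde{\mathcal H}.$$
The map $\mathcal X_\Sigma\to\mathcal H^M$ is the second projection followed by $r$. The first projection only restricts the gauge group, so it pulls $\omega$ back to $\omega$. Now apply smooth base change to $q$. On a fixed truncation of a cylinder all the groups act through finite dimensional quotients, so this is the usual base change theorem. ∎

**Theorem 3.4.** *The complexes $\mathcal D_Y$ lie in ${}^pD^{\geq0}$. Equivalently, $\dim p^{-1}(t^\lambda)\leq-\operatorname{ht}\lambda$ for every dominant coweight $\lambda$ of $G^M$.*

*Proof.* An equivariant complex lies in ${}^pD^{\geq0}$ exactly when its costalk at each point $t^\lambda$ vanishes in degrees less than $2\operatorname{ht}\lambda$. The costalk of $\mathcal D_Y$ in degree $k$ is $H^{BM}_{-k}(Y\cap p^{-1}(t^\lambda))$. So the two statements are equivalent.

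For the bigon we have $\mathcal G_\Sigma=L$ and $p(g)=(gL^+,g^{-1}L^+)$. The fiber over $(t^\lambda,t^\mu)$ is empty unless $\mu=\lambda^*$. In that case it is a coset of the stabilizer of $t^\lambda$ in $L^+$. It is therefore irreducible, of dimension $-2\operatorname{ht}\lambda=-\operatorname{ht}\lambda-\operatorname{ht}\lambda^*$.

The estimate passes to disjoint unions. The general case now follows from Proposition 3.3 and the t-exactness of $c$. ∎

We set $\mathcal R_Y={}^pH^0\mathcal D_Y$ and $\mathcal R_\Sigma=\varinjlim\mathcal R_Y$. By the theorem, a morphism from a perverse sheaf to $\mathcal D_\Sigma$ is the same as a morphism to $\mathcal R_\Sigma$.

## 4. The Fiber Functor

For a coweight $\nu$ of $G^M$, let $\mathbf B_\nu$ be the set of irreducible cylinders of dimension $-\operatorname{ht}\nu$ contained in $p^{-1}(\bar T_\nu)$. Put $\mathbf B_\Sigma=\bigsqcup\mathbf B_\nu$, and let $A_\Sigma$ be the free abelian group on $\mathbf B_\Sigma$.

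**Proposition 4.1.** *We have $\dim p^{-1}(\bar T_\nu)\leq-\operatorname{ht}\nu$, and $F(\mathcal R_\Sigma)=A_\Sigma$. The subgroup $F_\nu(\mathcal R_Y)$ is spanned by the elements of $\mathbf B_\nu$ contained in $Y$.*

*Proof.* Base change gives
$$H^k_{\bar T_\nu}(\mathcal G^M,\mathcal D_Y)=H^{BM}_{-k}(Y\cap p^{-1}\bar T_\nu).$$
By Theorem 3.4 and (2.1b), the left side is zero for $k<2\operatorname{ht}\nu$ and equals $F_\nu(\mathcal R_Y)$ for $k=2\operatorname{ht}\nu$. The vanishing gives the bound on the dimension. The right side for $k=2\operatorname{ht}\nu$ is then free on the components which attain the bound. ∎

In particular, the $\mathcal R_Y$ are flat and $\mathcal R_\Sigma$ is their union.

We now define a product on $A_\Sigma$. Let $Z\in\mathbf B_\nu$ and $Z'\in\mathbf B_{\nu'}$, and let $W$ be the closure of $Z\times Z'\times U$ in $\mathcal G_{\Sigma,X}$. Put
$$[Z]\cdot[Z']=\operatorname{div}_W(x).\tag{4.2}$$
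This is an effective cycle of dimension $-\operatorname{ht}(\nu+\nu')$, and by (2.1c) it lies in $p^{-1}(\bar T_{\nu+\nu'})$. So it is a non-negative integral combination of elements of $\mathbf B_{\nu+\nu'}$. For a disjoint union we have $A_{\Sigma_1\sqcup\Sigma_2}=A_{\Sigma_1}\otimes A_{\Sigma_2}$, compatibly with products. Associativity and commutativity will follow from section 5.

**Theorem 4.3.** *The product (4.2) is obtained by applying $F$ to a morphism $\mathcal R_\Sigma*\mathcal R_\Sigma\to\mathcal R_\Sigma$. In particular, it is $\check G^M$-equivariant.*

*Proof.* Let $f:\mathcal A\to\mathcal D_\Sigma$ and $f':\mathcal B\to\mathcal D_\Sigma$ be morphisms from flat perverse sheaves, and put $\mathcal C=\mathcal A*_X\mathcal B$. For $k=0,1$, Theorem 3.4 gives
$$\operatorname{Hom}(i^*\mathcal C,\,i^!\mathcal D_{\Sigma,X}[k])=\operatorname{Hom}(\mathcal A*\mathcal B,\,\mathcal D_\Sigma[k-2])=0 .$$
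Hence $f\boxtimes f'$ extends uniquely from $U$ to a morphism $\tilde f:\mathcal C\to\mathcal D_{\Sigma,X}$. The orientation class in $H^2(X,U)$ defines a natural transformation $i^*\to i^![2]$. Let $f\cdot f'$ be the composite
$$\mathcal A*\mathcal B\xrightarrow{\ i^*\tilde f\ }i^*\mathcal D_{\Sigma,X}\longrightarrow i^!\mathcal D_{\Sigma,X}[2]=\mathcal D_\Sigma .$$
It is natural in $f$ and $f'$. Taking $\mathcal A=\mathcal B=\mathcal R_Y$ and passing to the limit, we get a morphism $\mathcal R_\Sigma*\mathcal R_\Sigma\to\mathcal R_\Sigma$.

To compute its effect, take $a\in F_\nu(\mathcal A)$ and $b\in F_{\nu'}(\mathcal B)$, and let $d=2\operatorname{ht}(\nu+\nu')$. Let $C\subset\mathcal G_X^M$ be the union of $\bar T_\nu\times\bar T_{\nu'}\times U$ and of the subset $\bar T_{\nu+\nu'}$ of the fiber at $0$. It is closed by (2.1c).

Local acyclicity gives $i^!\mathcal C=(\mathcal A*\mathcal B)[-2]$. So the obstruction to extending $a\times b$ to a class $\xi\in H^d_C(\mathcal G^M_X,\mathcal C)$ lies in $H^{d-1}_{\bar T_{\nu+\nu'}}(\mathcal G^M,\mathcal A*\mathcal B)$, and this group is zero by (2.1b). The restriction $i^*\xi\in F_{\nu+\nu'}(\mathcal A*\mathcal B)$ is $a\otimes b$. Indeed, after we forget supports, this is the definition of the tensor structure of $F$.

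The class $\tilde f(\xi)$ lies in $H^{BM}_{2-d}(p^{-1}C)$. By Proposition 4.1, $p^{-1}C$ has dimension at most $1-d/2$, and its fiber at $0$ has dimension at most $-d/2$. Therefore $\tilde f(\xi)$ is determined by its restriction to $U$, and it is the closure of the cycle $f(a)\times f'(b)\times U$.

On Borel–Moore homology, $i^*\to i^![2]$ is the cap product with the inverse image of the orientation class. It takes the class of an irreducible variety $W$ dominating $X$ to $\operatorname{div}_W(x)$ [Fu, Ch. 19]. Thus $(f\cdot f')(a\otimes b)=f(a)\cdot f'(b)$. ∎

**Corollary 4.4.** *If $\Sigma$ is glued from $\Sigma'$, then the isomorphism*
$$A_\Sigma=F(c\,\mathcal R_{\Sigma'})\cong F(\mathcal R_{\Sigma'})=A_{\Sigma'}$$
*is multiplicative and $\check G^M$-equivariant. It is transitive for successive gluings.*

*Proof.* Keep the notation of the last proof, with $\Sigma'$ in place of $\Sigma$. By Proposition 3.3 over $X$, the morphism $c\tilde f$ is an extension of $cf\boxtimes cf'$. Such an extension is unique, so $c(f\cdot f')=cf\cdot cf'$. The rest follows from Lemma 3.2 and Proposition 3.3. ∎

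This isomorphism need not take $\mathbf B_\Sigma$ to $\mathbf B_{\Sigma'}$.

Next we relate $\mathbf B_\Sigma$ to the bases of [MV1]. Let $\check N$ be the positive maximal unipotent subgroup of $\check G$. For a dominant coweight $\lambda$ of $G^M$, let $\mathbf B^+_\lambda\subset\mathbf B_\lambda$ consist of the cylinders contained in $p^{-1}(t^\lambda)$.

**Proposition 4.5.** *a) The set $\mathbf B_\lambda^+$ is a basis of the $\check N^M$-invariant vectors of weight $\lambda$ in $A_\Sigma$.*

*b) The elements of $\mathbf B_\Sigma$ lying over $\overline{\mathcal G}_\lambda$ span a submodule, and so do those lying over $\overline{\mathcal G}_\lambda-\mathcal G_\lambda$. The quotient is a direct sum, indexed by $\mathbf B^+_\lambda$, of copies of the dual Weyl module of highest weight $\lambda$. The basis induced on each copy is the Mirković–Vilonen basis, given by the components of the $T_\nu\cap\mathcal G_\lambda$.*

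*Proof.* Let $j$ be the inclusion of $\mathcal G_\lambda$ and let $d=2\operatorname{ht}\lambda$. The complex $j^!\mathcal D_\Sigma$ lies in degrees $\geq -d$. Its cohomology in degree $-d$ is the local system spanned by the components of the fibers of $p$ which have dimension $-\operatorname{ht}\lambda$. As $\mathcal G_\lambda$ is simply connected, this is the constant sheaf with basis $\mathbf B_\lambda^+$. Hence
$$\operatorname{Hom}({}^pj_!\mathbb Z[d],\mathcal R_\Sigma)=\operatorname{Hom}(\mathbb Z[d],j^!\mathcal D_\Sigma)=\mathbb Z[\mathbf B^+_\lambda].$$
The highest weight vector of the Weyl module is the class with support at $t^\lambda$. The morphism attached to $Z\in\mathbf B_\lambda^+$ takes it to $[Z]$. The universal property of Weyl modules now gives a).

The submodules in b) are unions of modules $F(\mathcal R_Y)$. Restriction to $p^{-1}(\mathcal G_\lambda)$ maps the first of them to
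$$F({}^pH^0j_*j^!\mathcal D_\Sigma)=\mathbb Z[\mathbf B^+_\lambda]\otimes F({}^pj_*\mathbb Z[d]).$$
This map restricts cycles to an open set, so it kills those which lie over the boundary. Over $\mathcal G_\lambda$ the map $p$ is a fibration. The remaining elements of $\mathbf B_\nu$ therefore correspond bijectively to pairs consisting of an element of $\mathbf B^+_\lambda$ and a component of $T_\nu\cap\mathcal G_\lambda$ of dimension $\operatorname{ht}(\lambda-\nu)$. ∎

## 5. The dual group

We write $\mathcal R_2,A_2$ and $\mathcal R_3,A_3$ for the objects attached to the bigon and to the triangle.

**Proposition 5.1.** *The product (4.2) makes $A_2$ a commutative ring with unit $[L^+]$. The scheme $Q=\operatorname{Spec}A_2$ is a torsor under each of its two $\check G$-actions.*

*Proof.* For the bigon $\mathcal X_\Sigma=\mathcal H$ and $p=(\mathrm{id},\iota)$, where $\iota$ exchanges the two lattices. For flat $\mathcal A$ put $\mathcal A'=\iota^*\mathbb D\mathcal A$, where $\mathbb D$ is Verdier duality on $\mathcal G$. By adjunction,
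$$\operatorname{Hom}(\mathcal A\boxtimes\mathcal B,\mathcal R_2)=\operatorname{Hom}_{\mathcal H}(\mathcal A\otimes\iota^*\mathcal B,\omega)=\operatorname{Hom}(\mathcal B,\mathcal A').$$
Let $\kappa_{\mathcal A}:\mathcal A\boxtimes\mathcal A'\to\mathcal R_2$ correspond to the identity of $\mathcal A'$.

The functor $\mathcal A\mapsto\mathcal A'$ is an exact anti-equivalence of the category of flat objects. It is a tensor functor, because $\iota^*$ and relative duality make sense in families and preserve local acyclicity. So $F'(\mathcal A)=F(\mathcal A')^*$ is a second fiber functor.

We include in the tensor structure of $F'$ the Koszul sign for moving $F(\mathcal A')$ past $F(\mathcal B)$. This sign is a symmetric bicharacter of the parities, so $F'$ remains a symmetric tensor functor.

The scheme $Q_0=\operatorname{Isom}^\otimes(F,F')$ is a torsor under both $\operatorname{Aut}F=\check G$ and $\operatorname{Aut}F'=\check G$. Its coordinate ring is the sum of the spaces of matrix coefficients $F(\mathcal A)\otimes F(\mathcal A')$, modulo the relations which express naturality in $\mathcal A$. The $\kappa_{\mathcal A}$ satisfy these relations. They therefore define an equivariant map
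$$\kappa:\mathbb Z[Q_0]\to A_2 .$$

Since $F'$ is the twist of $F$ by $Q_0$, we have $(\mathbb Z[Q_0]\otimes F(\mathcal A)^*)^{\check G}=F(\mathcal A')$. So the equivariant maps from $F(\mathcal A)\otimes F(\mathcal B)$ to $\mathbb Z[Q_0]$ are also given by $\operatorname{Hom}(\mathcal B,\mathcal A')$, and $\kappa$ induces the identity on this group. Every $\check G\times\check G$-module is a quotient of a sum of such external products. Hence $\kappa$ is an isomorphism.

It remains to see that $\kappa$ is multiplicative. The relative dual of $\mathcal C=\mathcal A*_X\mathcal B$, pulled back by $\iota$, is $\mathcal C'=\mathcal A'*_X\mathcal B'$. Evaluation gives a morphism $\mathcal C\boxtimes_X\mathcal C'\to\mathcal D_{\Sigma,X}$. It equals $\kappa_{\mathcal A}\boxtimes\kappa_{\mathcal B}$ over $U$, and it induces $\kappa_{\mathcal A*\mathcal B}$ at $0$. By the construction in Theorem 4.3, $\kappa_{\mathcal A}\cdot\kappa_{\mathcal B}=\kappa_{\mathcal A*\mathcal B}$. This is the rule for multiplying matrix coefficients. Finally, $\kappa_\delta$ takes $1$ to $[L^+]$. ∎

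We write the action of $(a,b)\in\check G\times\check G$ on $Q$ as $y\mapsto ayb^{-1}$. The half turn of the bigon induces an involution $\tau$ of $Q$, and $\tau(ayb^{-1})=b\,\tau(y)\,a^{-1}$.

By Corollary 4.4, every $A_\Sigma$ is now a commutative ring, and every skeleton with oriented edges gives an isomorphism
$$(h_e)_{e\in E}:\operatorname{Spec}A_\Sigma\xrightarrow{\ \sim\ }Q^E .\tag{5.2}$$
Reversing $e$ replaces $h_e$ by $\tau h_e$. We must compare these isomorphisms for different skeleta, and we begin with the triangle.

Number its marked points $1,2,3$ in the order given by the orientation, so that $\partial_1\partial_2\partial_3=1$. Any two of its sides form a skeleton. Let $s=(2\rho)(-1)$. This is a central element of $\check G$ with $s^2=1$.

**Proposition 5.3.** *a) The map $h_{ij}:\operatorname{Spec}A_3\to Q$ is the same for both skeleta which contain the side $ij$.*

*b) There is a unique isomorphism $Q\cong\check G$, compatible with both actions, under which $h_{13}=h_{12}h_{23}$.*

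*c) Under this isomorphism $\tau(g)=sg^{-1}$.*

*Proof.* a) By symmetry it is enough to treat the side $12$. For either skeleton, $h_{12}^*$ is the map $a\mapsto a\otimes1$. It is induced by
$$\mathcal R_2\boxtimes\delta=c(\mathcal R_2\boxtimes\delta\boxtimes\delta)\longrightarrow c(\mathcal R_2\boxtimes\mathcal R_2)=\mathcal R_3 .$$
The first equality is compatible with $F\circ c\cong F$, by the uniqueness in Lemma 3.2.

The holonomy across the second ribbon is $\partial_3^{\pm1}$. So the arrow comes from the inclusion of the closed substack $\{\partial_3\in L^+\}$, on which the two lattices adjacent to the point $3$ coincide. This substack is the stack of the bigon obtained by forgetting the point $3$. The description does not involve the skeleton, which proves a). On cycles it reads
$$h_{12}^*[Z]=\big[\{\partial_1\in Z,\ \partial_3\in L^+\}\big].$$

b) By (5.2) we can write $h_{13}=\mu(h_{12},h_{23})$ for a map $\mu:Q\times Q\to Q$. Equivariance says that
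$$\mu(ayb^{-1},\,by'd^{-1})=a\,\mu(y,y')\,d^{-1}.$$
As $Q$ is a torsor on each side, it follows that $\mu(y,y')=u(y)\,y'$ for a unique map $u:Q\to\check G$, and that $u(ayb^{-1})=a\,u(y)\,b^{-1}$. Thus $u$ is an isomorphism, and $u(\mu(y,y'))=u(y)u(y')$. Any other equivariant isomorphism differs from $u$ by a central element, and multiplicativity forces this element to be $1$.

c) Equivariance gives $\tau(g)=zg^{-1}$ with $z$ central. We may compute $z$ over $\mathbb C$.

Choose an automorphism $\theta$ of $(G,B,T)$ which acts on coweights by $\lambda\mapsto\lambda^*$. By transport of structure it acts on $\check G$ and on $Q$, and by the uniqueness in b) these two actions agree.

The cohomological grading of $F$ is given by $2\rho$. The first Chern class of the determinant line bundle of the adjoint representation acts on $F\otimes\mathbb C$ as a regular nilpotent element of $\operatorname{Lie}\check N$ [G, YZ]. Both are fixed by $\theta$. So $\theta$ fixes the principal homomorphism $\varphi:SL_2\to\check G_{\mathbb C}$ which they determine.

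For dominant $\lambda$, let $x_\lambda\in A_2$ be the class of the irreducible fiber $p^{-1}(t^\lambda,t^{\lambda^*})$. By Proposition 4.5a, it is a nonzero function on $\check G$ of weight $(\lambda,\lambda^*)$, invariant under $\check N\times\check N$. In particular it has no zeros on the open Bruhat cell, which meets the image of $\varphi$. Therefore $x_\lambda\circ\varphi$ is a nonzero multiple of $\gamma^{2\operatorname{ht}\lambda}$, where $\gamma$ is the lower left entry on $SL_2$.

Both $\tau$ and $\theta$ exchange the cycles $x_\lambda$ and $x_{\lambda^*}$. Hence
$$x_\lambda(z\,\varphi(g)^{-1})=x_\lambda(\varphi(g))\qquad\text{for all } g\in SL_2 .$$
Inversion changes the sign of $\gamma$, so $\lambda(z)=(-1)^{2\operatorname{ht}\lambda}$. This holds for all dominant $\lambda$, and thus $z=s$. ∎

Note that parts a) and b) describe the group scheme $\check G$ in terms of cycles alone.

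We now define the dual side. Lift each marked point to the unit tangent bundle of $\Sigma$ by the positive tangent vector to the boundary. Let $\operatorname{Loc}_\Sigma$ be the $\mathbb Z$-scheme of $\check G$-local systems on the unit tangent bundle which have monodromy $s$ around the fibers and are trivialized at these points. The group $\check G^M$ acts by changing the trivializations. If $s=1$, these are ordinary framed local systems on $\Sigma$. In general a trivialization of the tangent bundle identifies them with ordinary ones.

Let $e$ be an oriented arc between marked points, normal to the boundary at its ends. We lift it to the unit tangent bundle by its tangent vector, adding a positive quarter turn at each end. Write $\psi(e)$ for the holonomy along this lift.

For any skeleton, the $\psi(e)$ identify $\operatorname{Loc}_\Sigma$ with $\check G^E$. In a disc, the lift of a chord is homotopic to the lift of the positively oriented boundary path with the same ends. Consequently, for any arc $e$ with reverse $\bar e$, and for any positively oriented triangle,
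$$\psi(\bar e)=s\,\psi(e)^{-1},\qquad\psi(13)=\psi(12)\,\psi(23).\tag{5.4}$$

We can now prove our main result.

**Theorem 5.5.** *For every marked surface $\Sigma$ there is a unique isomorphism of rings*
$$\mathbb Z[\operatorname{Loc}_\Sigma]\ \cong\ A_\Sigma=F(\mathcal R_\Sigma)$$
*under which $\psi(e)=h_e$ for every edge $e$ of every skeleton. It is $\check G^M$-equivariant, and it commutes with all orientation preserving diffeomorphisms of marked surfaces.*

*Proof.* By (5.2) and Proposition 5.3b, a skeleton with oriented edges gives an equivariant isomorphism
$$\operatorname{Spec}A_\Sigma\cong\check G^E\cong\operatorname{Loc}_\Sigma .$$
By Proposition 5.3c and the first relation in (5.4), it does not depend on the orientations of the edges.

For the triangle it does not depend on the skeleton. Indeed, the maps $h_{12},h_{23},h_{13}$ are well defined by Proposition 5.3a, and they satisfy the same relation as the holonomies.

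Now let $\Gamma$ and $\Gamma'$ differ by a slide. Let $\Sigma'$ be the disjoint union of the triangle of the slide and the ribbons of the remaining edges. Then $\Sigma$ is glued from $\Sigma'$, and $\Gamma,\Gamma'$ come from two skeleta of $\Sigma'$. By the transitivity in Corollary 4.4, both isomorphisms for $\Sigma$ factor as
$$\operatorname{Spec}A_\Sigma\cong\operatorname{Spec}A_{\Sigma'}\cong\operatorname{Loc}_{\Sigma'}\cong\operatorname{Loc}_\Sigma .$$
The outer maps are the same for $\Gamma$ and $\Gamma'$. The middle maps agree by the case of the triangle.

Lemma 2.2 now shows that the isomorphism is independent of the skeleton. A diffeomorphism carries the isomorphism defined by a skeleton to the one defined by its image. This gives the last assertion. ∎

Let us spell out what the theorem says about bases. Let $\Pi$ be a finite set of dominant coweights of $G$ such that $\bigcup_{\lambda\in\Pi}\mathcal G_\lambda$ is closed. Write $\mathbb Z[\check G]_\Pi$ for the largest submodule of $\mathbb Z[\check G]$, under the first action, whose dominant weights all lie in $\Pi$.

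**Corollary 5.6.** *The set $\mathbf B_\Sigma$ is a basis of $\mathbb Z[\operatorname{Loc}_\Sigma]$ with the following properties.*

*a) It is permuted by the mapping class group.*

*b) Its structure constants are non-negative integers. They are the multiplicities in (4.2).*

*c) It contains bases of $\mathbb Z[\operatorname{Loc}_\Sigma]^{\check N^M}$ and of $\mathbb Z[\operatorname{Loc}_\Sigma]^{\check G^M}$. The second consists of the components of dimension $0$ of $\{\partial_m\in L^+\text{ for all }m\}$.*

*d) For every skeleton and every choice of sets $\Pi_e$, it contains a basis of the subgroup $\bigotimes_{e}\mathbb Z[\check G]_{\Pi_e}$ of $\mathbb Z[\check G^E]=\mathbb Z[\operatorname{Loc}_\Sigma]$.*

*Proof.* Parts a) and b) follow from the theorem, since the definitions of $\mathbf B_\Sigma$ and of (4.2) involve no choices. Part c) follows from Proposition 4.5a, because the $\check G^M$-invariants are the $\check N^M$-invariants of weight zero.

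For d), let $L_\Pi\subset L$ be the preimage of $\bigcup_{\lambda\in\Pi}\mathcal G_\lambda$. By base change, $\mathcal R_{L_\Pi}$ is the largest subobject of $\mathcal R_2$ supported on this union in the first variable. So $F(\mathcal R_{L_\Pi})=\mathbb Z[\check G]_\Pi$. Now apply Propositions 3.3 and 4.1 to $Y=\prod_eL_{\Pi_e}$. ∎

For a surface of genus $h$ with one boundary circle and one marked point, part c) is the example given in the introduction.

**Corollary 5.7.** *Let $\Bbbk$ be a commutative noetherian ring of finite global dimension. Then $\mathcal R_\Sigma\otimes\Bbbk$ is a commutative algebra in the category of ind-objects of equivariant perverse $\Bbbk$-sheaves on $\mathcal G^M$. Global cohomology identifies its modules, as a tensor category, with the quasi-coherent sheaves on the stack $(\operatorname{Loc}_\Sigma/\check G^M)_\Bbbk$. This equivalence commutes with the mapping class group.*

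*Proof.* The equivalence (2.1d) holds over $\Bbbk$ and commutes with extension of scalars [MV2]. By Theorem 5.5 it takes $\mathcal R_\Sigma\otimes\Bbbk$ to the algebra $\Bbbk[\operatorname{Loc}_\Sigma]$. Equivariant modules over this algebra are the quasi-coherent sheaves on the quotient stack. ∎

For the disc with one marked point, $\mathcal R_\Sigma=\delta$ and the stack is $B\check G$. In this case the corollary is the theorem of [MV1, MV2].

*Remark 5.8.* The representation scheme of a closed surface is a closed subscheme of $\operatorname{Loc}_\Sigma$, where $\Sigma$ is the complement of a disc. Its coordinate ring is therefore spanned by the images of our cycles. We do not know whether a canonical basis can be extracted from them.

## 6. Appendix

Here we prove the two lemmas of section 2.

*Proof of Lemma 2.2.* We may assume that $\Sigma$ is connected. The bigon has only one skeleton. In the remaining cases $\Sigma$ has triangulations with vertex set $M$, and any two of them are related by flips [H]. Every skeleton extends, after an isotopy, to a triangulation.

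Fix a triangulation. Its dual graph has a vertex for each triangle, one further vertex for the exterior of $\Sigma$, which we call the root, and an edge for each edge of the triangulation. A subgraph $\Gamma$ with vertex set $M$ is a skeleton if and only if the edges not in $\Gamma$ form a spanning tree of the dual graph. In one direction, we collapse the triangles along the tree. In the other, the equality $H_*(\Sigma,\Gamma)=0$ says that the incidence matrix between these edges and the triangles is invertible, and this characterizes spanning trees.

An interior edge separates two distinct triangles, so its dual edge lies in some spanning tree. Hence two triangulations related by a flip contain a common skeleton. It remains to connect two skeleta in the same triangulation.

A spanning tree assigns to each triangle an *exit*, the side through which one moves towards the root. To pass from one tree to another, we change the exits one at a time, in order of increasing distance from the root in the second tree. At each step we still have a spanning tree. So we may suppose that just one exit changes, from the side $a$ to the side $b$ of a triangle $\Delta$. The skeleton then loses $b$ and gains $a$.

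The triangles whose route to the root passes through $\Delta$ form a polygon in which $a$ and $b$ are adjacent sides. The regions across $a$ and across $b$ do not belong to this polygon. All its other sides are therefore edges of both skeleta. Sliding the far end of $b$ along these sides, one after another, turns $b$ into $a$. ∎

*Proof of Lemma 2.3.* Reversing an edge inverts one coordinate. A slide replaces two of the holonomies $\partial_1,\partial_2,\partial_3$ of a triangle by two others. The assertion is stable under composition. So by Lemma 2.2 it suffices to treat the maps $a\mapsto a^{-1}$ and $(a,b)\mapsto(ab,b)$.

These maps and their inverses take bounded sets to bounded sets. On a bounded set, for each $n$ and all large $n'$, the conjugates of $L_{n'}$ by $a^{\pm1}$ and $b^{\pm1}$ lie in $L_n$. Thus the maps descend to maps from level $n'$ to level $n$, and they preserve cylinders.

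The fibers of the descended maps are, respectively,
$$L_n/aL_{n'}a^{-1}\qquad\text{and}\qquad(L_n/b^{-1}L_{n'}b)\times(L_n/L_{n'}).$$
Each factor is a homogeneous space of a unipotent group, hence an affine space. Its dimension is the index of one lattice of $\mathfrak g((t))$ in another. Since $\det\operatorname{Ad}=1$ on $G$, this index is $(n'-n)\dim G$.

Locally on the target we can choose representatives in $L$. Each factor then becomes the quotient of a constant unipotent group by a family of closed subgroups whose Lie algebras form a subbundle. So the maps are smooth.

The same argument applies to the groups $L_{X,n}$ over $X$, with all dimensions doubled. ∎
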